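\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=33mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathscr{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{levi}{Levi Problem for Stein Spaces}
\numberwithin{equation}{section}

\begin{document}

\title{The Levi problem on singular Stein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

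\begin{abstract}
We show that a locally Stein open subset of a Stein space need not be Stein. The counterexample is the complement of an irreducible hypersurface in a normal affine variety of dimension four whose singular locus is a smooth curve. It has a relatively compact variant, and a variant in a variety with rational singularities. Four is the least dimension of an affine variety that contains a Zariski-open counterexample. For unramified Riemann domains over Stein spaces we give a counterexample of dimension three, which is again the least possible.
\end{abstract}

\maketitle

\section{Introduction}

Whether an open subset of a Stein manifold is Stein can be decided near its boundary. To make this precise, call a holomorphic map $\Omega\to X$ \emph{locally Stein} if every point of $X$ has an open neighbourhood with Stein preimage, and call an open subset of $X$ locally Stein if its inclusion is. By theorems of Oka \cite{Oka} and of Docquier and Grauert \cite{DG}, a locally Stein unramified Riemann domain over a Stein manifold is Stein. The proofs rest on the boundary distance, which has no good substitute at singular points. The resulting question has been one of the central open problems on complex spaces since the 1960s; see \cite{AN, Siu, FN} and the survey \cite{ColSurvey}.

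\begin{levi}
Let $X$ be a Stein space. Is every locally Stein open subset of $X$ Stein? More generally, is every locally Stein unramified Riemann domain over $X$ Stein?
\end{levi}

The answer is positive if the singularities of $X$ are isolated. This is due to Andreotti and Narasimhan \cite{AN} for open subsets, and to Col\c{t}oiu and Diederich \cite{CD07} for Riemann domains. Nemirovski \cite{Nem} gave a positive answer for the Stein spaces in his class $\mathscr{Q}_G$, which consists of semistable quotients of big open subsets of Stein $G$-manifolds. He also proved that unramified domains over spaces in this class have Stein envelopes of holomorphy. In the other direction, there are locally Stein maps from non-Stein manifolds to Stein manifolds: the ramified domain of Forn\ae ss \cite{Fornaess}, and the fibre bundles of Skoda \cite{Skoda}, Demailly \cite{Demailly}, and Coeur\'e and Loeb \cite{CL}. These maps are not local isomorphisms, and we know of no earlier counterexample to either question above.

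We answer both questions in the negative. Our main result shows that the theorem of Andreotti and Narasimhan fails as soon as the singular locus is a curve.

\begin{thm}\label{mainthm}
There exist a normal affine variety $X$ of dimension four, whose singular locus is a smooth curve, and an irreducible hypersurface $A\subset X$ containing this curve, such that the manifold $\Omega:=X\setminus A$ has the following properties.
\begin{enumerate}
\item[(\ref{mainthm}.1)] The open subset $\Omega$ is locally Stein in $X$.
\item[(\ref{mainthm}.2)] It is not Stein. Moreover, there is a relatively compact Stein open subset $U\subset X$ such that $\Omega\cap U$ is locally Stein in $X$ and not Stein.
\item[(\ref{mainthm}.3)] It has no Stein envelope of holomorphy.
\end{enumerate}
\end{thm}

Products with $\C^k$ give counterexamples in all higher dimensions. Spaces in class $\mathscr{Q}_G$ have rational singularities \cite[Sect.~4]{Greb}, but this property alone does not account for Nemirovski's theorem:

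\begin{cor*}[Cor.~\ref{cor:rational}]
There is an affine fourfold with rational singularities that contains a locally Stein Zariski-open subset which is not Stein.
\end{cor*}

We also determine the least dimension of a counterexample, both for Zariski-open subsets and for Riemann domains.

\begin{thm*}[Thms.~\ref{thm:threefolds} and \ref{thm:domain}]
A locally Stein Zariski-open subset of an affine variety of dimension at most three is Stein. On the other hand, there is a locally Stein unramified Riemann domain over a normal Stein space of dimension three which is not Stein.
\end{thm*}

Our use of quotient presentations follows Greb's work \cite{Greb} on analytic quotients of algebraic $G$-varieties, where the Levi problem serves only as motivation. There, spaces are studied through presentations as semistable quotients of open subsets of $G$-varieties. The main step compares two properties of a morphism, being locally Stein and being affine, and uses that affineness can be tested locally on the base. Greb shows that the two properties agree for quotient maps onto compact spaces, and points to the classical Stein but non-affine varieties to explain why they differ for other morphisms \cite[Sect.~3.5]{Greb}.

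A similar contrast appears here. Serre's Stein but non-affine surfaces form a family $W\to B$ over an affine curve. This morphism is locally Stein, and we prove in Section~\ref{subsect:functions} that $W$ is not Stein. We then present $W$ as the quotient by $\C^*$ of an open subset $\Omega$ of an affine cone $X$. A semistable quotient neither creates nor destroys Steinness, so the defect of the fibration $W\to B$ passes to the open embedding $\Omega\subset X$. In dimension three, by contrast, a locally Stein open embedding of varieties is affine outside a finite set, and this gives the positive result.

Several ingredients have a history. Cones were used to construct unexpected open subsets of Stein spaces by Grauert \cite{Grauert} and by Col\c{t}oiu and Diederich \cite{CD97}, and Neeman \cite{Neeman} constructed quasi-affine Stein varieties that are not affine. Playing the growth of the monodromy against the maximum principle is the mechanism behind the fibre bundles cited above. For bundles with fibre $(\C^*)^n$ over annuli it was worked out in terms of Laurent coefficients by Zaffran \cite{Zaffran08}. The new point in Theorem~\ref{mainthm} is a non-Stein bundle with Stein base and fibre that is Zariski-open in a \emph{projective} family, so that the cone construction applies to it. The total space of our three-dimensional Riemann domain is the manifold of Coeur\'e and Loeb; in that case our only contribution is to spread it over a Stein space.

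\section{Preliminaries}

Complex spaces are reduced and have countable topology. Varieties are defined over $\C$ and are not distinguished from their associated complex spaces. We write $\OO(Z)$ for the holomorphic and $\C[Z]$ for the regular functions on $Z$. Cohomology groups of varieties are algebraic. If $Z$ is a space over $B$, then $Z_{B'}$ and $Z_t$ denote the preimages of a subset $B'\subset B$ and of a point $t\in B$.

\subsection{Stein spaces and semistable quotients}
We use the following facts.
\begin{enumerate}
\item[(S1)] Products and closed subspaces of Stein spaces are Stein. Hence so is the intersection of two Stein open subsets of a complex space.
\item[(S2)] A complex space is Stein if and only if its normalisation is Stein \cite{NarNormal}.
\item[(S3)] A complex space with a continuous strictly plurisubharmonic exhaustion function is Stein \cite{NarLevi}.
\item[(S4)] Let $G$ be a complex reductive Lie group. A \emph{semistable quotient} of a holomorphic $G$-space $Z$ is an invariant, surjective, locally Stein map $q\colon Z\to Q$ with $(q_*\OO_Z)^G=\OO_Q$. For such a map, $Z$ is Stein if and only if $Q$ is Stein; see \cite{Snow, HMP}.
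\end{enumerate}
We apply (S4) only to principal $\C^*$-bundles and to quotients by finite groups, where it is classical.

\subsection{Cones over a curve}\label{subsect:cones}
Let $B$ be a smooth affine curve, and let $Y\to B$ be a smooth projective surjective morphism with connected fibres of positive dimension. Let $L$ be a very ample line bundle on $Y$ such that
\[
R:=\bigoplus_{m\ge 0}H^0(Y,L^m)
\]
is generated over $R_0=\C[B]$ by elements $\sigma_1,\dots,\sigma_n\in R_1$. Every sufficiently high power of an ample line bundle has this property.

The \emph{cone} $X:=\Spec R$ is a normal affine variety. It is a closed subvariety of $B\times\C^n$, stable under scalar multiplication on $\C^n$, and contains the \emph{vertex curve} $C:=B\times\{0\}$. The total space $\widetilde X$ of $L^{-1}$ has a proper birational morphism $\widetilde X\to X$, which contracts the zero section onto $C$ and identifies its complement with $X\setminus C$. We thus obtain a principal $\C^*$-bundle
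\[
q\colon X\setminus C\longrightarrow Y.
\]
For an open subset $B'\subset B$ we set
\[
U(B'):=\Bigl\{\xi\in X_{B'} \Bigm| \sum\nolimits_i|\sigma_i(\xi)|^2<1\Bigr\}.
\]
This open set is Stein by (S1). It is relatively compact in $X$ if $B'$ is relatively compact in $B$.

Let $W\subset Y$ be open, and set $\Omega:=q^{-1}(W)$. The fibres of $\Omega\cap U(B')\to W_{B'}$ are punctured discs. A holomorphic function $f$ on $\Omega\cap U(B')$ therefore has a Laurent expansion
\begin{equation}\label{eq:weights}
f=\sum_{m\in\Z}f_m,\qquad f_m(\lambda\xi)=\lambda^m f_m(\xi),
\end{equation}
in which $f_m$ is a holomorphic section of $L^m$ over $W_{B'}$.

\begin{prop}[Passing to the cone]\label{prop:cone}
Assume that $W\to B$ is surjective.
\begin{enumerate}
\item If $W\to B$ is locally Stein, then $\Omega$ and $\Omega\cap U(B')$ are locally Stein in $X$.
\item Let $B'\ne\emptyset$, and assume that every holomorphic function on $W_{B'}$ is constant on each fibre $W_t$. Then $f_m=0$ for all $m<0$ and all $f\in\OO(\Omega\cap U(B'))$. In particular, neither $\Omega\cap U(B')$ nor $\Omega$ is Stein.
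\end{enumerate}
\end{prop}

\begin{proof}
Let $\xi\in X$ lie over $t\in B$, and let $V$ be an open neighbourhood of $t$ such that $W_V$ is Stein. Then $X_V$ is an open neighbourhood of $\xi$. The set $\Omega\cap X_V=q^{-1}(W_V)$ is Stein by (S4), and its intersection with $U(B')$ is Stein by (S1). This proves (1).

For (2), let $m>0$ and $t\in B'$. Since $L$ is very ample and $\dim Y_t>0$, there is a section $\sigma\in R_1$ that vanishes at some point of $W_t$ but not identically on $Y_t$. The product $\sigma^m f_{-m}$ is a holomorphic function on $W_{B'}$ with a zero on $W_t$, so it vanishes on all of $W_t$. As $Y_t$ is a connected manifold, the zero set of $\sigma$ is nowhere dense in it. Hence $f_{-m}$ vanishes on $W_t$.

Now fix $\xi\in\Omega\cap U(B')$. We have shown that $\lambda\mapsto f(\lambda\xi)$ extends holomorphically across $\lambda=0$ for every $f$. By the maximum principle, the holomorphically convex hull of the circle $\{\lambda\xi : |\lambda|=1\}$ in $\Omega\cap U(B')$ contains all points $\lambda\xi$ with $0<|\lambda|\le 1$. For $\lambda\to0$ these converge to a point of $C$, which is not in $\Omega$. So the hull is not compact, and $\Omega\cap U(B')$ is not Stein. By (S1), neither is $\Omega$.
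\end{proof}

\section{Proof of the main result}

Throughout this section $B:=\C\setminus\{1,-1\}$, with coordinate $t$, and $E\subset B\times\PP^2$ is the family of elliptic curves
\[
y^2=4x^3-3x-t.
\]
Its discriminant $27(1-t^2)$ has no zeros on $B$, and its $j$-invariant $1728/(1-t^2)$ is not constant. Let $\Lambda_t\subset\C$ be the period lattice of $dx/y$, so that the Weierstrass functions $(\wp,\wp')$ identify $\C/\Lambda_t$ with $E_t$. Over any disc in $B$ the lattices $\Lambda_t$ have a basis $\omega_1,\omega_2$ that depends holomorphically on $t$. We always order it so that $\tau:=\omega_1/\omega_2$ has positive imaginary part.

\subsection{A family of Serre surfaces}\label{subsect:family}
Let $E^0\subset E$ be the complement of the zero section, and let $E^1\subset E$ be the complement of the divisor of zeros of $x$. These two Zariski-open sets cover $E$, and $y/x$ is regular on their intersection. Glue $E^0\times\PP^1$ and $E^1\times\PP^1$, with affine fibre coordinates $w_0$ and $w_1$, by
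\begin{equation}\label{eq:glue}
w_1=w_0+\frac{y}{2x}.
\end{equation}
The result $Y$ is the projectivisation of an algebraic vector bundle of rank two on $E$. So $Y\to B$ is smooth and projective, with connected two-dimensional fibres. Let $H\subset Y$ be the section $\{w_i=\infty\}$ of $Y\to E$. By \eqref{eq:glue} its normal bundle is trivial. We set
\[
W:=Y\setminus H.
\]
This is the universal vector extension of $E$. Its fibres are Serre's examples of Stein surfaces that are not affine \cite[Chap.~VI, \S3]{HartshorneAmple}. We need the classical uniformisation of these surfaces in families, and include the proof.

\begin{lemma}\label{lem:uniformisation}
There are natural biholomorphisms $W_t\cong(\Lambda_t\otimes_\Z\C)/\Lambda_t$. Over a disc $V\subset B$, after the choice of a basis $\omega_1,\omega_2$, they combine to a biholomorphism
\[
W_V\cong V\times(\C/\Z)^2\cong V\times(\C^*)^2
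\]
over $V$. In particular, $W\to B$ is locally Stein.
\end{lemma}

\begin{proof}
Let $\zeta$ be the Weierstrass zeta function of $\Lambda_t$, and define the homomorphism $\eta\colon\Lambda_t\to\C$ by $\zeta(z+\omega)=\zeta(z)+\eta(\omega)$. The functions $\wp$, $\zeta$ and the numbers $\eta(\omega_i)$ depend holomorphically on $t$. Send $(z,s)\in\C^2$ to the point of $W_t$ that lies over the class of $z$ in $E_t$ and has fibre coordinate
\[
w_0=\zeta(z)-s,\qquad\text{respectively}\qquad w_1=\zeta(z)+\frac{\wp'(z)}{2\wp(z)}-s.
\]
The two formulas agree by \eqref{eq:glue}. The second one is holomorphic at the lattice points, because $\zeta$ and $\wp'/(2\wp)$ have simple poles there with residues $1$ and $-1$.

This map is invariant under the translations by $(\omega,\eta(\omega))$, $\omega\in\Lambda_t$. For fixed $z$ it maps the $s$-line isomorphically onto a fibre of $W\to E$. It thus identifies $W_t$ with the quotient of $\C^2$ by these translations, holomorphically in $t$. Legendre's relation $\omega_1\eta(\omega_2)-\omega_2\eta(\omega_1)=2\pi i$ shows that $\omega\mapsto(\omega,\eta(\omega))$ extends to a $\C$-linear isomorphism $\Lambda_t\otimes_\Z\C\to\C^2$. The lemma follows.
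\end{proof}

\subsection{Holomorphic functions on the family}\label{subsect:functions}
Although $W$ is locally a product with $(\C^*)^2$, none of the non-constant functions on the fibres survives globally.

\begin{thm}\label{thm:functions}
There is a compact set $K\subset B$ with the following property. If $B'\subset B$ is a connected open set containing $K$, then every holomorphic function on $W_{B'}$ is constant on each fibre $W_t$.
\end{thm}

We will regard all the non-constant Laurent coefficients of such a function as a single holomorphic function on the covering space
\[
S:=\bigl\{(t,v) \bigm| t\in B,\ v\in\Hom(\Lambda_t,\Z)\setminus\{0\}\bigr\}\longrightarrow B.
\]
This is a disconnected Riemann surface on which $t$ is a local coordinate. We write $\nabla$ and $\Delta$ for the Euclidean gradient and Laplacian in this coordinate. Define $N\colon S\to(0,\infty)$ and $\theta\colon B\to[0,\infty)$ by
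\[
N(t,v):=\frac{|v(\omega_1)\omega_2-v(\omega_2)\omega_1|}{\sqrt{\im(\omega_1\overline{\omega}_2)}}=\frac{|v(\omega_1)-\tau\, v(\omega_2)|}{\sqrt{\im\tau}},\qquad
\theta(t):=\frac{|\tau'(t)|^2}{(\im\tau(t))^2}.
\]
Both are unchanged by the action of $SL_2(\Z)$ on bases, so they are well defined. Since the $j$-invariant is not constant, $\theta$ is not identically zero.

Locally uniformly in $t$, the function $N$ is comparable to $|v(\omega_1)|+|v(\omega_2)|$. Consequently,
\begin{equation}\label{eq:proper}
N\colon S_K\to[0,\infty)\ \text{ is proper for every compact } K\subset B.
\end{equation}
Near a given point of $S$ we may choose the basis so that $v(\omega_2)=0$. Then $N$ is a constant multiple of $(\im\tau)^{-1/2}$. As $\im\tau$ is harmonic and $|\nabla\im\tau|=|\tau'|$, we obtain
\begin{equation}\label{eq:N}
|\nabla N|=\tfrac12\sqrt{\theta}\,N,\qquad \Delta N=\tfrac34\,\theta N.
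\end{equation}
The next lemma uses the positivity of $\Delta N$ to cut off $N$ in the base direction without losing subharmonicity.

\begin{lemma}[A barrier]\label{lem:barrier}
There is a smooth function $\psi\colon B\to\R$ such that $D:=\{\psi>0\}$ is non-empty and relatively compact in $B$, and such that $N\psi^2$ is subharmonic on $S_D$.
\end{lemma}

\begin{proof}
Choose a closed disc $K_0\subset B$, with centre $t_0$, and a number $c>0$ such that $\theta\ge c$ on $K_0$. Let $g$ be a smooth real function on $\C$ that equals $\log|t-t_0|$ outside $K_0$, and set
\[
h:=3g-\log|t^2-1|.
\]
The function $h$ is smooth on $B$, is harmonic outside $K_0$, and tends to $+\infty$ at $1$, $-1$ and $\infty$. Put $\psi:=1-\varepsilon h$, with $\varepsilon>0$ so small that $\psi\ge\frac12$ and $|\Delta\psi|\le c/16$ on $K_0$. Then $D$ contains $K_0$ and is relatively compact in $B$. Considering $K_0$ and $D\setminus K_0$ separately, we see that
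\begin{equation}\label{eq:psi}
\Delta\psi+\tfrac18\,\theta\psi\ge0\quad\text{on } D.
\end{equation}
On $S_D$, the identities \eqref{eq:N} give
\begin{align*}
\Delta(N\psi^2)
&=\psi^2\Delta N+4\psi\,\nabla N\cdot\nabla\psi+2N|\nabla\psi|^2+2N\psi\Delta\psi\\
&\ge N\Bigl(\tfrac34\theta\psi^2-2\sqrt{\theta}\,\psi|\nabla\psi|+2|\nabla\psi|^2+2\psi\Delta\psi\Bigr)\\
&=2N\Bigl(|\nabla\psi|-\tfrac12\sqrt{\theta}\,\psi\Bigr)^2+2N\psi\Bigl(\Delta\psi+\tfrac18\theta\psi\Bigr).
\end{align*}
This is non-negative by \eqref{eq:psi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:functions}]
Take $\psi$ and $D$ as in Lemma~\ref{lem:barrier}, and set $K:=\overline D$. Let $B'\supset K$ be connected and open, and let $f\in\OO(W_{B'})$.

Every $v\in\Hom(\Lambda_t,\Z)$ extends $\C$-linearly to $\Lambda_t\otimes_\Z\C$. By Lemma~\ref{lem:uniformisation} it therefore defines a holomorphic function $\chi_v:=\exp(2\pi i v)$ on $W_t$. The $\chi_v$ are the Laurent monomials of $W_t\cong(\C^*)^2$, so there is a unique expansion
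\[
f|_{W_t}=\sum_{v\in\Hom(\Lambda_t,\Z)}a(t,v)\,\chi_v.
\]
No basis enters the definition of the coefficients. Cauchy's formula in a local trivialisation shows that those with $v\neq0$ form a holomorphic function $a$ on $S_{B'}$.

Cover $K$ by finitely many closed discs in $B'$. Over each of them, apply Cauchy's estimate on the four tori in $(\C^*)^2$ with radii $(e^{\pm\ell},e^{\pm\ell})$. This bounds $|a(t,v)|$ by a constant, depending on $\ell$ but not on $(t,v)$, times $\exp\bigl(-\ell(|v(\omega_1)|+|v(\omega_2)|)\bigr)$. As $\ell\ge0$ is arbitrary, for every $r\ge0$ there is a constant $c_r$ with
\begin{equation}\label{eq:decay}
\log|a|\le c_r-rN\quad\text{on } S_K.
\end{equation}

For a positive integer $k$, consider
\[
u_k:=\log|a|+kN\psi^2\colon S_K\longrightarrow[-\infty,\infty).
\]
This function is upper semicontinuous. By Lemma~\ref{lem:barrier} it is subharmonic, or identically $-\infty$, on each component of $S_D$. Since $\psi$ vanishes on $\partial D$, we have $u_k\le c_0$ on $S_{\partial D}$. Applying \eqref{eq:decay} with $r>k\max_K\psi^2$ and using \eqref{eq:proper}, we see that all sets $\{u_k\ge\gamma\}$, $\gamma\in\R$, are compact.

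Suppose that $\sup u_k>c_0$. Then the supremum is attained, and the set where this happens is a compact subset of $S_D$. By the maximum principle it is also open. Its image in $\C$ is then non-empty, compact and open, which is absurd. Hence
\[
\log|a|\le c_0-kN\psi^2\quad\text{on } S_D\quad\text{for all } k.
\]
As $c_0$ does not depend on $k$, it follows that $a=0$ on $S_D$. Every component of $S_{B'}$ covers the connected set $B'$ and so meets $S_D$. By the identity theorem $a$ vanishes identically, which means that $f$ is constant on every fibre.
\end{proof}

\subsection{Proof of (\ref{mainthm}.1) and (\ref{mainthm}.2): $\Omega$ is locally Stein but not Stein}\label{subsect:mainproof}
Apply the construction of Section~\ref{subsect:cones} to $Y\to B$ and any line bundle $L$ as specified there. The cone $X$ is a normal affine variety of dimension four, and it is smooth outside the smooth curve $C$. It is singular at every point of $C$. Indeed, the first higher direct image of the structure sheaf under the resolution $\widetilde X\to X$ corresponds to the module $\bigoplus_{m\ge0}H^1(Y,L^m)$. Its degree zero part $H^1(Y,\OO_Y)=H^1(E,\OO_E)$ is an invertible $\C[B]$-module, so its support is all of $C$.

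Set $\Omega:=q^{-1}(W)$. The complement $A=q^{-1}(H)\cup C$ is the closure of $q^{-1}(H)$, because $H\to B$ is surjective. Hence it is an irreducible hypersurface.

By Lemma~\ref{lem:uniformisation} and Proposition~\ref{prop:cone}(1), the set $\Omega$ is locally Stein in $X$. This is (\ref{mainthm}.1). Next, choose a connected, relatively compact open set $B'\subset B$ that contains the compact set of Theorem~\ref{thm:functions}, and put $U:=U(B')$. Proposition~\ref{prop:cone} shows that $\Omega\cap U$ is locally Stein in $X$, and that neither $\Omega\cap U$ nor $\Omega$ is Stein. This is (\ref{mainthm}.2). \qed

\subsection{Proof of (\ref{mainthm}.3): there is no Stein envelope}
By a \emph{Stein envelope of holomorphy} of $\Omega$ we mean a holomorphic map $\Omega\to Z$ to a Stein space such that $\OO(Z)\to\OO(\Omega)$ is bijective. By the open mapping theorem, this bijection is then an isomorphism of Fr\'echet algebras.

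We recall two facts about a Stein space $Z$ from \cite{Forster}. Every continuous character $e$ of $\OO(Z)$ is the evaluation at a point $z$. The closure of an ideal of $\OO(Z)$ consists of all global sections of the ideal sheaf it generates. Hence the closure of $(\ker e)^2$ is the space of functions whose germ at $z$ lies in $\mathfrak m_z^2$, and it has finite codimension. It follows that the continuous linear forms $\delta$ on $\OO(Z)$ with
\begin{equation}\label{eq:derivation}
\delta(fg)=e(f)\,\delta(g)+\delta(f)\,e(g)
\end{equation}
form a finite-dimensional space. We show that this fails for $\OO(\Omega)$.

Apply Theorem~\ref{thm:functions} and Proposition~\ref{prop:cone}(2) with $B'=B$. They show that the expansion \eqref{eq:weights} of any $f\in\OO(\Omega)$ has no negative terms, and that $f_0$ is a function on $B$. Fix $b\in B$. Then $e(f):=f_0(b)$ is a continuous character of $\OO(\Omega)$, and for every $\xi\in\Omega_b$ the continuous linear form $\delta_\xi(f):=f_1(\xi)$ satisfies \eqref{eq:derivation}. It remains to see that the $\delta_\xi$ span an infinite-dimensional space. Equivalently, the holomorphic sections of $L$ over $W$ have to restrict to an infinite-dimensional space of sections over $W_b$.

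For $k\ge0$, the elements of $M_k:=H^0(Y,L(kH))$ are sections of $L$ over $W$. The $\C[B]$-module $M_k$ is finitely generated and torsion-free, and $M_k/(t-b)M_k$ injects into $H^0(Y_b,L(kH))$. So the restrictions of its elements to $W_b$ form a space whose dimension is the rank of $M_k$. This rank equals $h^0(Y_t,L(kH))$ for general $t$.

On the ruled surface $Y_t$, the elliptic curve $H_t$ satisfies $H_t^2=0$, and so $K_{Y_t}\cdot H_t=0$ by adjunction. Also $h^2(Y_t,L(kH))=0$ by Serre duality, since $K_{Y_t}-L-kH_t$ has negative degree on the rulings. Riemann--Roch now gives
\[
h^0(Y_t,L(kH))\ge\chi(Y_t,L)+k\,(L\cdot H_t).
\]
The right-hand side does not depend on $t$ and tends to infinity with $k$. This proves (\ref{mainthm}.3) and completes the proof of Theorem~\ref{mainthm}. \qed

\section{Singularities and dimension of counterexamples}

\subsection{Rational singularities}
The singularities of the cone constructed above are not rational, because the fibres $Y_t$ are irregular surfaces. Dividing by an involution removes the irregularity.

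\begin{cor}\label{cor:rational}
There is an affine fourfold with rational singularities that contains a locally Stein Zariski-open subset which is not Stein.
\end{cor}

\begin{proof}
The formula $(t,x,y,w_i)\mapsto(t,x,-y,-w_i)$ is compatible with \eqref{eq:glue}. It defines an involution $\iota$ of $Y$ over $B$ that preserves $W$. Let $L$ be a high power of $L_0\otimes\iota^*L_0$, with $L_0$ ample. Then $L$ is $\iota$-linearised, and we may assume that $H^i(Y,L^m)=0$ for all $i,m>0$. The involution acts on $X$, $\widetilde X$ and $\Omega$, and $\Omega/\iota$ is Zariski-open in the normal affine variety $X/\iota$.

For every disc $V\subset B$ the quotient $\Omega_V/\iota$ is Stein by (S4), so $\Omega/\iota$ is locally Stein in $X/\iota$. Since $\Omega$ is not Stein, (S4) also shows that $\Omega/\iota$ is not Stein.

The variety $\widetilde X/\iota$ has finite quotient singularities, which are rational, and the morphism $\widetilde X/\iota\to X/\iota$ is proper and birational. For $i>0$ we have
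\[
H^i(\widetilde X/\iota,\OO)=\bigoplus_{m\ge0}H^i(Y,L^m)^\iota=H^i(E,\OO_E)^\iota=0,
\]
because $H^i(E,\OO_E)=0$ for $i\ge2$, while $\iota$ acts on $H^1(E,\OO_E)$ as $-1$. As $X/\iota$ is affine, the higher direct images of the structure sheaf vanish. Hence $X/\iota$ has rational singularities.
\end{proof}

\subsection{Zariski-open subsets of threefolds}
In Theorem~\ref{mainthm} the embedding $\Omega\subset X$ is locally Stein, but it fails to be affine along the whole curve $C$. There is no room for this in dimension three. The patching at the end of the following proof is in the manner of \cite{AN}.

\begin{thm}\label{thm:threefolds}
Let $X$ be an affine variety of dimension at most three. Then every locally Stein Zariski-open subset $\Omega\subset X$ is Stein.
\end{thm}

\begin{proof}
By (S2) we may assume that $X$ is normal and irreducible. We may also assume that $\Omega$ and $A:=X\setminus\Omega$ are non-empty. Holomorphic functions on a normal space extend across analytic sets of codimension at least two. As $\Omega$ is locally Stein, $A$ is therefore of pure codimension one.

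\smallskip
\noindent\textbf{Claim.} \emph{There is a finite set $P\subset A$ such that the inclusion $\Omega\to X\setminus P$ is an affine morphism.}
\smallskip

Let $T$ be the local ring of a scheme-theoretic point of $X$ that lies on $A$ and has codimension at most two. Let $\Omega_T$ be the preimage of $\Omega$ in $\Spec T$. If $\dim T=1$, then $\Omega_T$ is the generic point, which is affine. If $\dim T=2$, then the ideal $I\subset T$ of $A$ satisfies $\dim T/I=1$, and the completion of $T$ is a domain because $T$ is normal and excellent. The Hartshorne--Lichtenbaum theorem \cite[Thm.~3.1]{HartshorneCD} says that in this situation $H^i_I(M)=0$ for all $i\ge2$ and all $T$-modules $M$. So quasi-coherent sheaves on $\Omega_T$ have no higher cohomology, and $\Omega_T$ is affine by Serre's criterion.

Affineness spreads from a local ring to a Zariski neighbourhood \cite[8.10.5]{EGA}, and it is a local property on the target. Hence the inclusion is affine over the complement of a closed set $P\subset A$ of codimension at least three. This proves the claim.

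Let $g_1,\dots,g_r$ generate the ideal of $A$. Cover $X\setminus P$ by finitely many principal open sets $\{h\neq0\}$ contained in it. Each $\Omega\cap\{h\ne0\}$ is affine, and the $g_i$ have no common zero on it. Clearing denominators, we obtain an identity
\[
h^k=\sum\nolimits_i g_if_i,\qquad f_i\in\C[\Omega].
\]
Let $u$ be the sum of the functions $|f_i|^2$ obtained from all these identities. Then $u$ is plurisubharmonic on $\Omega$, and it tends to infinity along every sequence that converges to a point of $A\setminus P$.

Embed $X$ as a closed subvariety of $\C^n$. Choose $\varepsilon>0$ so small that the balls of radius $3\varepsilon$ around the points $p\in P$ are disjoint and meet $\Omega$ in Stein open sets $\Omega_p$. Let $\varphi_p$ be a smooth plurisubharmonic exhaustion function of $\Omega_p$. The shell
\[
\Sigma_p:=\{\xi\in X \mid \varepsilon\le\|\xi-p\|\le2\varepsilon\}
\]
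is compact and disjoint from $P$, so $u$ is proper on $\Omega\cap\Sigma_p$. Consequently there is a smooth, convex, increasing function $\beta$ with $\beta(s)\ge s$ such that $\beta(u)>\varphi_p$ on $\Omega\cap\Sigma_p$ for all $p\in P$. Define a function on $\Omega$ by
\[
\Phi(\xi):=\begin{cases}
\max\{\beta(u(\xi)),\varphi_p(\xi)\}&\text{if }\|\xi-p\|<2\varepsilon\text{ for some }p\in P,\\
\beta(u(\xi))&\text{otherwise.}
\end{cases}
\]
The two formulas agree on the shells, so $\Phi$ is continuous and plurisubharmonic. It is non-negative and tends to infinity at every point of $A$. Therefore $\Phi+\|\xi\|^2$ is a strictly plurisubharmonic exhaustion function, and $\Omega$ is Stein by (S3).
\end{proof}

\subsection{Riemann domains over threefolds}
An \emph{unramified Riemann domain} over $X$ is a connected Hausdorff complex space with a locally biholomorphic map to $X$. If $X$ is Stein of dimension at most two, then its normalisation has isolated singularities. In that case all locally Stein unramified Riemann domains over $X$ are Stein, by \cite{CD07} and (S2). So the dimension in the next result is optimal.

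\begin{thm}\label{thm:domain}
There exist a normal Stein surface $Z$ with one singular point, and a locally Stein unramified Riemann domain over $\C^*\times Z$ which is not Stein.
\end{thm}

The domain is the bundle of Coeur\'e and Loeb \cite{CL}, whose fibre was related to cusps and Inoue--Hirzebruch surfaces by Zaffran \cite{Zaffran01}. We include the short argument, of the type used in those papers, showing that it is not Stein.

\begin{proof}
Let $M\subset\R^2$ be the image of the ring of integers of $\Q(\sqrt5)$ under the two real embeddings. Let $\alpha:=(3+\sqrt5)/2$, a unit with conjugate $\alpha^{-1}$. On the product $\HH^2$ of two upper half-planes we use coordinates $z_1,z_2$ with imaginary parts $y_1,y_2$. The quotient $F:=\HH^2/M$ is a Reinhardt domain in $\C^2/M\cong(\C^*)^2$ with convex logarithmic image, so it is Stein.

The automorphism $g(z_1,z_2):=(\alpha z_1,\alpha^{-1}z_2)$ generates a free and properly discontinuous action on $F$. The space
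\[
Z:=F/\langle g\rangle\cup\{\infty\}
\]
is a normal complex surface in which the sets $\{y_1y_2>c\}\cup\{\infty\}$ form a neighbourhood basis of the cusp $\infty$; see \cite[Sect.~2]{Hirzebruch}.

The function $\rho:=(y_1y_2)^{-1}$, extended by $\rho(\infty):=0$, is a continuous exhaustion function of $Z$. It is strictly plurisubharmonic away from $\infty$. Choose $c>0$ so small that $\{\rho<3c\}$ embeds as a locally closed subspace of a unit ball, with coordinates $\xi$. On this set replace $\rho$ by $\max\{\rho,\,c+c\|\xi\|^2\}$. The new function equals $\rho$ where $\rho>2c$, and equals $c+c\|\xi\|^2$ near $\infty$. It is thus a strictly plurisubharmonic exhaustion function, and $Z$ is Stein by (S3).

Let $\Omega$ be the quotient of $\C\times F$ by the cyclic group generated by $(s,z)\mapsto(s+1,gz)$. The map
\[
\pi\colon\Omega\to\C^*\times Z,\qquad [s,z]\mapsto\bigl(e^{2\pi is},[z]\bigr),
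\]
is an infinite cyclic covering of $\C^*\times(Z\setminus\{\infty\})$, hence an unramified Riemann domain. For a disc $V\subset\C^*$ we have $\pi^{-1}(V\times Z)\cong V\times F$. So $\pi$ is locally Stein.

Put $\kappa:=\log\alpha$. For $0<b<\pi/(2\kappa)$, consider the holomorphic map
\[
s\longmapsto\Bigl(s,\ \frac{i\,e^{\kappa s}}{\cos\kappa b},\ \frac{i\,e^{-\kappa s}}{\cos\kappa b}\Bigr)
\]
on the strip $|\im s|\le b$. It takes values in $\C\times\HH^2$ and intertwines $s\mapsto s+1$ with $(s,z)\mapsto(s+1,gz)$. It therefore defines a holomorphic map from a closed annulus to $\Omega$. On the boundary of the strip we have $y_1=e^{\kappa\operatorname{Re}s}$ and $y_2=e^{-\kappa\operatorname{Re}s}$. So for every $b$ the boundary of the annulus is mapped into the image $K\subset\Omega$ of
\[
\Bigl\{(s,z)\in\C\times F \Bigm| 0\le\operatorname{Re}s\le1,\ |\im s|\le\frac{\pi}{2\kappa},\ y_1=y_2^{-1}=e^{\kappa\operatorname{Re}s}\Bigr\}.
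\]
This set is compact, because $\R^2/M$ is compact. By the maximum principle, the holomorphically convex hull of $K$ contains all the annuli. At $s=0$, the continuous function $y_1y_2$ on $\Omega$ takes the value $(\cos\kappa b)^{-2}$, which is unbounded as $b\to\pi/(2\kappa)$. Hence the hull is not compact, and $\Omega$ is not Stein.
\end{proof}

\subsection*{Concluding remark}
For open subsets, the Levi problem has a positive answer in dimension at most two by \cite{AN} and (S2), and a negative answer in every dimension from four on by Theorem~\ref{mainthm}. We do not know the answer for arbitrary open subsets of Stein threefolds. By Theorem~\ref{thm:threefolds}, a counterexample in an affine threefold cannot be Zariski-open. In view of Corollary~\ref{cor:rational} and \cite{Nem}, it is also natural to ask what happens for Stein spaces with log terminal singularities.

\end{document}
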